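\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{dfn}{Definition}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Deforming planar elastic bodies]{Deforming planar elastic bodies\\ by the gradient flow of a polyconvex energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The mean curvature flow of area-preserving maps, extended to maps with variable Jacobian, is used to construct the $L^2$ gradient flow of neo-Hookean and related energies on a two-dimensional torus. For compressible and incompressible materials, and for initial deformations of arbitrary finite energy, the implicit time discretization converges strongly along a subsequence to a global solution. This solution tends exponentially to a homogeneous deformation.
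\end{abstract}
\maketitle

\section{Introduction}

Evans, Savin and Gangbo \cite{esg} drew attention to the problem of constructing the $L^2$ gradient flow
\begin{equation}\label{gf}
\partial_t f=\dv DW(Df)
\end{equation}
of the energies $I(f)=\int W(Df)\,dx$ of nonlinear elasticity. Such a $W$ is polyconvex but not convex, and it is infinite unless $\det Df>0$. By the methods of Ball \cite{ba1}, one can solve each step of the implicit scheme
\begin{equation}\label{scheme}
f^n\ \text{ minimizes }\ I(f)+\frac1{2\tau}\|f-f^{n-1}\|_2^2 .
\end{equation}
The difficulty is to let $\tau\to0$. The energy bound gives only weak convergence of the gradients, and polyconvexity does not make the stress weakly continuous.

In this article we solve the problem for periodic deformations of the plane and a class of energies containing the neo-Hookean ones. The tool is the idea of Wang \cite{wa} and Medo\v s--Wang \cite{mw} of deforming a symplectomorphism by the mean curvature flow of its graph. We find that in two dimensions this deformation decreases the elastic energy, at a rate which controls the second derivatives of the map.

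For a $2\times2$ matrix $A$, write $E=\frac12|A|^2$ and $J=\det A$. We consider
\[W(A)=\Phi(E)+h(J).\]
Here $\Phi\in C^2[0,\infty)$ is convex, $\Phi(0)=0$, and for some $p\ge2$
\begin{equation}\label{phi}
C^{-1}(1+E)^{\frac p2-1}\le\Phi'(E)\le C(1+E)^{\frac p2-1},\qquad E\Phi''(E)\le C\Phi'(E).
\end{equation}
The neo-Hookean case is $\Phi(E)=E$. For a \emph{compressible} material, $h=+\infty$ on $(-\infty,0]$, while on $(0,\infty)$ it is nonnegative, convex and $C^2$, with
\begin{equation}\label{h}
Jh'(J)\le C(1+h(J)),\qquad \lim_{J\to0}J^{s+2}h''(J)\in(0,\infty)\quad\text{for some }s\ge0 .
\end{equation}
Examples are $J-1-\log J$ and $J^{-s}+J^2$ with any $s>0$. For an \emph{incompressible} material, $h(1)=0$ and $h=+\infty$ elsewhere. In that case \eqref{gf} stands for
\begin{equation}\label{gfi}
\partial_tf=\dv(\Phi'(E)Df)+(\cof Df)\nabla\pi,\qquad \det Df=1,
\end{equation}
with an unknown pressure $\pi$.

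Fix a matrix $L$ with $W(L)<\infty$, and let $\T=\R^2/\Z^2$ and $\T'=\R^2/L\Z^2$. A \emph{deformation} is a map $f:\R^2\to\R^2$ such that $f(x)-Lx$ is $\Z^2$-periodic; it induces a map $\T\to\T'$. Integrals and norms are taken over one period cell. Let $\A$ be the set of deformations of class $W^{1,p}$ which have finite energy and are uniform limits of homeomorphic deformations.

Finite energy does not make $DW(Df)$ integrable. Following Ball \cite{ba2}, we formulate the equation by means of the Kirchhoff stress and the energy-momentum tensor
\[K(A)=\Phi'AA^T+Jh'\,\Id,\qquad S(A)=\Phi'A^TA+(Jh'-W)\,\Id .\]

\begin{dfn}\label{weak}
Let $g\in\A$ and $v\in L^2$. We say that $g$ balances $v$ if
\begin{align}
\int K(Dg):D\varphi(g)+v\cdot\varphi(g)\,dx&=0,\label{outer}\\
\int S(Dg):D\psi+v\cdot(Dg\,\psi)\,dx&=0\label{inner}
\end{align}
for all smooth vector fields $\varphi$ on $\T'$ and $\psi$ on $\T$. In the incompressible case the terms with $h'$ are omitted, and $\varphi,\psi$ are required to be divergence-free. A weak solution is an $L^2$-continuous path $f:[0,\infty)\to\A$ with $\partial_tf\in L^2(\T\times(0,\infty))$ such that $f(t)$ balances $\partial_tf(t)$ for almost every $t$.
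\end{dfn}

Given $f^0=f_0\in\A$ and $\tau>0$, solve \eqref{scheme} in $\A$ and put $f_\tau(t)=f^n$ for $(n-1)\tau<t\le n\tau$. Our main result reads as follows.

\begin{thm}\label{main}
Let $f_0\in\A$. Every sequence $\tau\to0$ has a subsequence along which $f_\tau$ converges strongly in $L^p_{loc}([0,\infty);W^{1,p})$. The limit $f$ has these properties:

1) It is a weak solution for all $t\geq 0$, with $f(0)=f_0$. For $t_0=0$ and for almost every $t_0>0$,
\begin{equation}\label{ei}
I(f(t))+\int_{t_0}^t\|\partial_tf\|_2^2\le I(f(t_0))\qquad\text{for all }t\ge t_0 .
\end{equation}

2) For almost every $t$, $Df(t)$ is approximately differentiable almost everywhere, and
\begin{equation}\label{second}
\int_0^\infty\!\!\int\frac{\det Df}{|Df|^2}\,|D^2f|^2\,dx\,dt\le C\,I(f_0).
\end{equation}
In the compressible case, \eqref{gf} holds almost everywhere with these derivatives. In the incompressible case, for almost every $t$ equation \eqref{gfi} holds with $f(t)\in W^{2,q}$ and $\pi(t)\in W^{1,q}$ for all $q<2$.

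3) As $t\to\infty$, $f(t)$ converges exponentially in $W^{1,p}$ to the map $Lx+b$ which has the same mean as $f_0$.
\end{thm}

Each $f(t)$ is injective almost everywhere. It is a homeomorphism in the incompressible case, and also when $p>2$ and $s\ge p/(p-2)$ (see \S2.2). In Eulerian variables, the incompressible neo-Hookean flow describes a Hookean fluid obeying Darcy's law, and we obtain the following.

\begin{cor}\label{darcy}
Let $f_0$ be an area-preserving homeomorphic deformation of class $W^{1,2}$. The system
\[u+\nabla P=\dv(FF^T),\qquad \partial_tF+u\cdot\nabla F=(Du)F,\qquad \dv u=0\]
on $\T'$, with the second equation in conservation form, has a global distributional solution with $F(0)=Df_0\circ f_0^{-1}$ and $\det F=1$. Moreover $F\to L$ exponentially in $L^2$.
\end{cor}

When $W$ depends on the determinant alone, \cite{esg} reduces \eqref{gf} to a scalar diffusion equation, and the time discretization was studied by Ambrosio, Lisini and Savar\'e \cite{als}. The reduction is lost once a term $|Df|^2$ is present. B\"ogelein, Dacorogna, Duzaar, Marcellini and Scheven \cite{bd} treat systems for which the functional $I$ itself is convex. For nonconvex problems, the scheme has been used to produce Young measure solutions \cite{kp}, and Brenier \cite{br} obtained dissipative solutions of the magnetic analogue of Corollary~\ref{darcy}. Existence theorems for related evolutions with a singular determinant term, such as \cite{mr}, add a second gradient to the energy. For a single incompressible minimization problem, see \cite{ck,gjk}. We know of no earlier global existence theorem with large data for \eqref{gf} or \eqref{gfi} with a neo-Hookean energy. We do not prove uniqueness or smoothness, and we do not treat other boundary conditions or higher dimensions.

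The geometric input is the following result of \cite{wa}, which is the flat case $n=1$ of \cite[Proposition 2]{mw}.

\begin{thm}\label{wang}\cite{wa,mw}
Let $\Sigma_t\subset\R^2\times\R^2$ be a smooth mean curvature flow of graphs of area-preserving diffeomorphisms, and let $*\Omega$ be the Jacobian of the projection of $\Sigma_t$ to the first factor. Then
\[\Big(\frac d{dt}-\Delta\Big){*\Omega}=(2|\II|^2-|H|^2)\,{*\Omega}\ge\frac23|\II|^2\,{*\Omega}.\]
\end{thm}

Testing a minimizing movement with a second flow is the flow interchange method of Matthes, McCann and Savar\'e \cite{mms}. A different flow which preserves diffeomorphisms of flat tori was found by Andrews and Carapetis \cite{ac}.

The argument has five steps.

Step 1. The singular values of an area-preserving map are reciprocal, so the inverse metric of its graph has trace one. We use this to extend the mean curvature flow to all orientation-preserving maps, and show that the extended flow decreases both terms of $I$. (See \S2.1 and \S3.1.)

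Step 2. The extended flow exists for all time, because a blow-up limit has constant Jacobian and is then flat by Theorem~\ref{wang}. (See \S3.2.)

Step 3. We use this flow as a competitor in \eqref{scheme}. This bounds the second derivatives of $f^n$ by the discrete velocity, uniformly in $\tau$. (See \S3.3.)

Step 4. We rule out oscillation and concentration of the stress, and let $\tau\to0$. (See \S3.4 and \S3.5.)

Step 5. We bound the excess energy by the square of the velocity, which gives exponential convergence. (See \S3.6.)

\section{Preliminaries}
\subsection{Singular values of orientation-preserving maps}

Let $A\in GL^+(2)$ have singular values $\lambda_1,\lambda_2$, and put $N=\lambda_1+\lambda_2$. Then $J\le E$ and $N^2\le4E$. The map $A/\sqrt J$ is symplectic, and the inverse of the metric induced on its graph is
\[a=a(A)=\big(\Id+J^{-1}A^TA\big)^{-1}.\]
Its eigenvalues are $a_1=\lambda_2/N$ and $a_2=\lambda_1/N$, so $\tr a=1$. Writing $|\xi|_a^2=a\xi\cdot\xi$, we have
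\begin{equation}\label{lin}
JN^{-2}|\xi|^2\le|\xi|_a^2,\qquad |(\cof A)\xi|\le N|\xi|_a .
\end{equation}

Now let $A=Df$, where $f$ is smooth and $J>0$. Let $\theta$ be the rotation angle in the polar decomposition of $A$. The vector field $\omega=(-\partial_2\theta,\partial_1\theta)$ is globally defined and divergence-free. Put
\[V=a^{ij}\partial_{ij}f,\qquad G=a^{ij}\partial_iA:\partial_jA,\qquad T=A^T\Delta f-\nabla E,\qquad Y=T-2J\omega .\]
By \eqref{lin},
\begin{equation}\label{Glow}
G\ge \frac{J}{4E}|D^2f|^2 .
\end{equation}

\begin{lem}\label{alg}
The following hold at every point.

(a) $(\cof A)^TV=J\omega+a\nabla J$ and $A^TV=a\nabla E+Y+J\omega$.

(b) $\Delta f\cdot V=G+\frac12\dv Y+\omega\cdot\nabla J$.

(c) The quantity $R=\frac1{2E}\nabla E\cdot Y-\frac12\dv Y$ satisfies $|R|\le G$.

(d) $|V|^2\le G$, $|T|^2\le N^2G$ and $|\nabla E|_a^2\le2EG$.
\end{lem}

\begin{proof}
The computation is given in the Appendix.
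\end{proof}

\subsection{Deformations of finite energy}

By \eqref{phi}, $\Phi/E$ is comparable to $\Phi'$, and
\begin{equation}\label{convex}
\Phi(\tfrac12|B|^2)\ge\Phi(E)+\Phi'(E)A:(B-A)+C^{-1}\big(|B-A|^2+|B-A|^p\big).
\end{equation}
By \eqref{h}, in the compressible case $h\to\infty$ and $-Jh'/h\to s$ as $J\to0$. Hence
\begin{equation}\label{stress}
|K|+|S|\le C(1+W).
\end{equation}
In both cases the sublevel sets of $W$ are compact subsets of $GL^+(2)$. We use three known facts.

(F1) Suppose that deformations $f_k$ are uniform limits of homeomorphisms, are bounded in $W^{1,p}$, and have nonnegative Jacobians. They are equicontinuous by the Courant--Lebesgue lemma. A subsequence converges uniformly and weakly in $W^{1,p}$, and its Jacobians converge weakly in $L^1$ to the Jacobian of the limit \cite{mu}. Thus integrals of lower semicontinuous convex functions of $Df$ or of $J$ are lower semicontinuous along it. In particular \eqref{scheme} has a solution.

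(F2) A monotone map of class $W^{1,p}$ between two tori is a limit of diffeomorphisms, uniformly and strongly in $W^{1,p}$. This is a case of the approximation theorem of Iwaniec and Onninen for surfaces \cite{io}, which extends \cite{iko}. Uniform limits of homeomorphisms are monotone, so every $g\in\A$ is such a limit of smooth diffeomorphic deformations.

(F3) Every $g\in\A$ lies in $W^{1,2}$ and has $J>0$ almost everywhere. Images and preimages of null sets are therefore null, and the area formula holds (see \cite{hk}). Since the degree is one, $g:\T\to\T'$ is a bijection up to null sets. If $|Dg|^2/J\in L^1$, then $g$ is open and discrete \cite{is}, and hence a homeomorphism. This covers the two cases named after Theorem~\ref{main}.

The tensor
\[\sigma(A)=\Phi'(E)\,(2E\,\Id-A^TA)=\Phi'(E)(\cof A)^T\cof A\]
is positive semidefinite and has trace $2E\Phi'$.

\begin{lem}\label{limit}
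Let $g\in\A$ be the limit in $W^{1,p}$ of smooth diffeomorphisms $f_j$ with $\limsup_j\int\Phi'G\le B^2$. Then:

(a) $\|\nabla(\eta(Dg))\|_2\le C_\eta B$ for every $\eta\in C_c^\infty(GL^+(2))$.

(b) $Dg$ is approximately differentiable almost everywhere. Its derivative $D^2g$ is symmetric, and $\int\Phi'G\le B^2$ holds for $g$.

(c) The distribution $\dv\sigma(Dg)$ is the function given by the chain rule, and its $L^1$ norm is at most $CB\,I(g)^{1/2}$.

(d) If $J=1$ almost everywhere, then $\|\nabla\log E\|_2\le CB$. For each $k<\infty$, $\|E\|_k$ is bounded in terms of $k$, $B$ and $I(g)$, and $g\in W^{2,q}$ for all $q<2$.
\end{lem}

\begin{proof}
Part (a) follows from \eqref{Glow}. Since $Dg\in GL^+(2)$ almost everywhere, it gives approximate differentiability.

Given $\eta$, choose a matrix-valued $\tilde\eta\in C^\infty_c(GL^+(2))$ with $\tilde\eta(A)=A$ near the support of $\eta$. Then
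\begin{equation}\label{wk}
\eta(Df_j)D^2f_j=\eta(Df_j)\nabla(\tilde\eta(Df_j))\rightharpoonup\eta(Dg)D^2g\quad\text{in }L^2 .
\end{equation}
This gives the symmetry of $D^2g$. The bound in (b) follows by lower semicontinuity, letting $\eta$ increase to $1$.

For a smooth map, $\dv\sigma=-\Phi'T+\Phi''(\cof A)^T(\cof A)\nabla E$. By \eqref{lin} and Lemma~\ref{alg}(d),
\[|\dv\sigma|\le C\,\Phi^{1/2}(\Phi'G)^{1/2}.\]
Along $f_j$ the functions $\Phi(E)$ converge in $L^1$, so the functions $\dv\sigma(Df_j)$ are equi-integrable. Their weak limit is identified by \eqref{wk}. This proves (c).

If $J=1$, a smooth truncation of $\log E$ from above has the form $\eta(Dg)+\mathrm{const}$. By \eqref{Glow}, $|\nabla\log E|^2\le8G$, which gives the first bound in (d). Trudinger's inequality gives the second. Finally $|D^2g|^2\le4EG$, and truncating $Dg$ in the same way shows that $Dg\in W^{1,q}$.
\end{proof}

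\subsection{Stress fields with integrable divergence}

The next lemma limits the stress carried by a set of small perimeter.

\begin{lem}\label{strip}
On a flat two-torus, let $X$ be an integrable field of positive semidefinite symmetric matrices and $\mu$ an integrable function, with
\[\|X-\mu\,\Id\|_1+\|\dv(X-\mu\,\Id)\|_1\le B .\]
Let $0\le u\le1$ be a function with $\|u\|_{BV}\le\delta$, and put $U=\{u=1\}$. Then there is a set $U'$ with $|U'|\le C\delta$ such that
\[\int_U(\tr X-2\mu)\le C\int_{U'\setminus U}\mu_++C\delta B .\]
The constant depends only on the torus.
\end{lem}

\begin{proof}
Let $\nu$ be a primitive vector of the dual lattice. The fibers of $y\mapsto\nu\cdot y\in\R/\Z$ are closed geodesics. Let $Z\subset\R/\Z$ be the set of values whose fiber meets $U$ in positive length, and let $U_\nu$ be the union of these fibers. Then $U\subset U_\nu$ up to a null set. On each such fiber $u$ has essential supremum $1$, so its $BV$ norm there is at least $C^{-1}$. Slicing gives $|Z|\le C\delta$.

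Let $\beta$ be the periodic function with $\beta(0)=0$ and $\beta'=1_Z-|Z|$, so that $|\beta|\le|Z|$. Testing $\dv(X-\mu\,\Id)$ with the Lipschitz field $\beta(\nu\cdot y)\nu$ gives
\[\int_{U_\nu}\big(X\nu\cdot\nu-\mu|\nu|^2\big)\le C\delta B .\]
On $U_\nu\setminus U$ the integrand is at least $-\mu_+|\nu|^2$.

The directions of the dual lattice are dense, so we can choose three such vectors with $\Id=\sum c_i\,\nu_i\otimes\nu_i$ and $c_i>0$. Add the three inequalities with these weights, and take $U'=\bigcup U_{\nu_i}$.
\end{proof}

\section{Proof of Theorem 1}
\subsection{Evolution of the energy along the extended flow}

Consider the equation
\begin{equation}\label{flow}
\partial_tf=a^{ij}(Df)\,\partial_{ij}f .
\end{equation}
It is strictly parabolic while $J>0$, and it is invariant under multiplication of $f$ by a positive constant. When $J\equiv1$, it is the nonparametric form of the mean curvature flow of the graph of $f$.

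\begin{pro}\label{evolution}
Let $f$ be a smooth family of deformations which solves \eqref{flow} and has $J>0$. Then for every convex $\kappa\in C^2(0,\infty)$,
\begin{equation}\label{dJ}
\frac d{dt}\int\kappa(J)=-\int\kappa''(J)|\nabla J|_a^2 .
\end{equation}
For every convex $\Psi\in C^2[0,\infty)$ with $\Psi\ge0$ and $\Psi(0)=0$,
\begin{equation}\label{dE}
\frac d{dt}\int\Psi(E)\le-\int\frac{\Psi(E)}E\,G .
\end{equation}
\end{pro}

\begin{proof}
The Piola identity and Lemma~\ref{alg}(a) give
\[\partial_tJ=\dv\big((\cof A)^TV\big)=\omega\cdot\nabla J+\dv(a\nabla J).\]
Since $\dv\omega=0$, this implies \eqref{dJ}. Next, by Lemma~\ref{alg}(a) and (b),
\begin{align*}
-\frac d{dt}\int\Psi(E)&=\int\Psi''\nabla E\cdot A^TV+\Psi'\Delta f\cdot V\\
&=\int\Psi''|\nabla E|_a^2+\Psi'G+\nabla(\Psi')\cdot Y+\tfrac12\Psi'\dv Y+\omega\cdot\nabla(J\Psi')\\
&=\int\Psi''|\nabla E|_a^2+\Psi'G-\tfrac12\Psi'\dv Y .
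\end{align*}
Adding $\int\dv\big(\frac{\Psi}{2E}Y\big)=0$ turns the last line into
\[\int\Psi''|\nabla E|_a^2+\Psi'G+\Big(\Psi'-\frac\Psi E\Big)R .\]
By convexity $\Psi'\ge\Psi/E$, so \eqref{dE} follows from $R\ge-G$.
\end{proof}

\subsection{Long-time existence of the extended flow}

\begin{pro}\label{long}
If the initial map is a smooth diffeomorphic deformation, then \eqref{flow} has a smooth solution for all $t\ge0$, and this solution consists of diffeomorphisms.
\end{pro}

\begin{proof}
Short-time existence is standard. Apply Proposition~\ref{evolution} to $E^k$ and $J^{-k}$ and let $k\to\infty$. This shows that $\max E$ does not increase and $\min J$ does not decrease. Thus $Df$ stays in a compact subset of $GL^+(2)$, and each $f(t)$ is a diffeomorphism by Hadamard's theorem.

If $D^2f$ is bounded, then so is $\partial_tf$, and $Df$ is H\"older continuous in space and time. Schauder estimates then bound all higher derivatives. Hence, if the maximal time is finite, there are points $(x_j,t_j)$ with
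\[\Lambda_j=|D^2f(x_j,t_j)|=\max_{t\le t_j}|D^2f|\to\infty .\]
A subsequence of the maps
\[\Lambda_j\big(f(x_j+\Lambda_j^{-1}x,\,t_j+\Lambda_j^{-2}t)-f(x_j,t_j)\big)\]
converges smoothly on compact sets to a solution on $\R^2\times(-\infty,0]$, which we again call $f$. Its gradient lies in the same compact set, its higher derivatives are bounded, $f(0,0)=0$, and $|D^2f(0,0)|=1$.

We first show that $J$ is constant. Each $f(t)$ is a diffeomorphism of $\R^2$. In the variable $y=f(x,t)$, the density $\varrho=1/J$ satisfies $\partial_t\varrho+\dv_y(\varrho V)=0$. By Lemma~\ref{alg}(a),
\[\varrho V=J^{-1}A\omega-AaA^T\nabla_y\varrho .\]
The field $J^{-1}A\omega=(-\partial_{y_2}\theta,\partial_{y_1}\theta)$ is divergence-free in $y$. Therefore
\[\partial_t\varrho=\dv_y(AaA^T\nabla_y\varrho).\]
This equation is uniformly parabolic and $\varrho$ is a bounded ancient solution. The Nash--Moser H\"older estimate \cite{mo}, applied on large cylinders, shows that $\varrho$ is constant.

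After multiplying $f$ by a constant, we have $J\equiv1$ and still $D^2f(0,0)\ne0$. The graphs $\Sigma_t$ now move by mean curvature, and $*\Omega=1/N$ has a positive lower bound. We argue as in \cite[\S3.3]{mw}. Let $\rho=(4\pi|t|)^{-1}\exp(-|X|^2/4|t|)$ for $X\in\R^4$. The graphs are uniformly Lipschitz, so $\Theta(t)=\int_{\Sigma_t}\rho$ is bounded. By Huisken's formula \cite{hu}, $\Theta$ is nonincreasing, and it tends to $1$ as $t\to0$. The weighted form of that formula and Theorem~\ref{wang} give
\[\frac d{dt}\int_{\Sigma_t}(1-{*\Omega})\rho\le-C^{-1}\int_{\Sigma_t}|\II|^2\rho .\]
So the right side is integrable in time, and there are $t_j\to-\infty$ with $|t_j|\int_{\Sigma_{t_j}}|\II|^2\rho\to0$.

The surfaces $|t_j|^{-1/2}\Sigma_{t_j}$ are graphs of uniformly Lipschitz maps. They do not escape to infinity, since $\Theta\ge1$. The second derivatives of these maps tend to zero in $L^2_{loc}$, so a subsequence converges in $W^{1,2}_{loc}$ to an affine map. A plane has Gaussian area at most $1$, and therefore $\Theta\equiv1$. Equality in Huisken's formula gives $\Sigma_t=|t|^{1/2}\Sigma_{-1}$. The curvature stays bounded as $t\to0$, so it vanishes identically. This contradicts $D^2f(0,0)\neq0$.
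\end{proof}

\subsection{The estimate for one time step}

For a smooth diffeomorphism $f$ and $0<c<1$, put
\[\D_c(f)=\int\Phi'G+\int_{\{c<J<1\}}h''|\nabla J|_a^2 .\]
The second term is omitted in the incompressible case.

\begin{pro}\label{step}
Let $\tau>0$ and $\tilde f\in\A$. Suppose $g$ minimizes $I+\frac1{2\tau}\|\cdot-\tilde f\|_2^2$ in $\A$, and put $v=(g-\tilde f)/\tau$. Then $g$ balances $v$. Moreover, for each $c\in(0,1)$ there are smooth diffeomorphic deformations $f_j$, converging to $g$ uniformly and in $W^{1,p}$, with
\[\limsup_j\D_c(f_j)\le C_0\|v\|_2^2 .\]
The constant $C_0$ depends only on $\Phi$.
\end{pro}

\begin{proof}
Equations \eqref{outer} and \eqref{inner} come from composing $g$ with the flow of $\varphi$ on the left and with the flow of $\psi$ on the right. Differentiation under the integral is justified by \eqref{stress}, as in \cite{ba2}.

In the compressible case, choose $\hat h$ with $\hat h''=\chi h''$, where $\chi\in C_c(0,\infty)$, $0\le\chi\le1$, and $\chi=1$ on $[c,1]$. In the incompressible case let $\hat h=0$. Then $\hat h$ is convex and Lipschitz on $[0,\infty)$, and $h-\hat h$ is the limit of an increasing sequence of convex Lipschitz functions $\kappa_i$.

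By (F2), take smooth diffeomorphisms $g_k\to g$. Their Jacobians converge in $L^1$. Let $g_k(t)$ be their flows given by Proposition~\ref{long}. Fix $t>0$ and put $d_k=\int_0^t\D_c(g_k(t'))\,dt'$. By Proposition~\ref{evolution}, $\int(\Phi+\hat h)$ decreases by at least $d_k/C$ during $[0,t]$. None of the integrals $\int\kappa_i(J)$ increases, as one sees by smoothing $\kappa_i$. Since $|V|^2\le G$, we also have
\begin{equation}\label{move}
\|g_k(t')-g_k\|_2^2\le Ct\,d_k\qquad(0\le t'\le t).
\end{equation}

Pass to a subsequence such that $d_k\to d$ and $g_k(t)\to\hat g$ in the sense of (F1). Let $k\to\infty$ and then $i\to\infty$. We obtain $\hat g\in\A$ and
\[I(\hat g)\le I(g)-d/C,\qquad\|\hat g-g\|_2^2\le Ctd .\]
The minimality of $g$ now gives
\[\frac dC\le\int v\cdot(\hat g-g)+\frac1{2\tau}\|\hat g-g\|_2^2\le\|v\|_2(Ctd)^{1/2}+\frac{Ctd}{2\tau}.\]
When $t$ is small compared with $\tau$, it follows that $d\le C_0t\|v\|_2^2$.

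Choose $t_k\in[0,t]$ with $\D_c(g_k(t_k))\le d_k/t$. Letting $t\to0$, select a diagonal sequence $f_j$ from the maps $g_k(t_k)$. It satisfies the required bound on $\D_c$. It converges to $g$ in $L^2$ by \eqref{move}, and hence uniformly and weakly in $W^{1,p}$. The upper limit of $\int\Phi$ along it is at most the value for $g$, so the convergence is strong by \eqref{convex}.
\end{proof}

\subsection{Exclusion of oscillation and concentration}

From now on constants may depend on $I(f_0)$. Let $\K(M)$ be the set of $g\in\A$ such that:
\begin{itemize}
\item $I(g)\le I(f_0)$ and $\int(g-f_0)=0$;
\item $g$ balances some $v$ with $\|v\|_2\le M$;
\item for each $c$, $g$ has approximations as in Proposition~\ref{step} with $\limsup\D_c\le C_0M^2$.
\end{itemize}
Lemma~\ref{limit} applies to these maps with $B^2=C_0M^2$.

In the compressible case put $P=h-Jh'$, a nonincreasing function of $J$, and
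\[z=2E\Phi'-\Phi-P,\qquad\text{so that}\qquad S=z\,\Id-\sigma .\]
For neo-Hookean equilibria this quantity was used by Bauman, Owen and Phillips \cite{bop}. Equation \eqref{inner} says that $\nabla z=\dv\sigma+A^Tv$. By Lemma~\ref{limit}(c) and the Sobolev inequality, every $g\in\K(M)$ satisfies
\begin{equation}\label{z}
z\in W^{1,1},\qquad\|z-\bar z\|_2\le C\|\nabla z\|_1\le CM,\qquad|\bar z|\le C,
\end{equation}
where $\bar z$ is the mean of $z$.

Fix $c_*\in(0,1)$ such that $h''>0$, $h'<0$ and $h\ge1$ on $(0,c_*]$. If $s<1$, we also require $h+Jh'\ge\frac{1-s}2h$ there. Then
\begin{equation}\label{small}
W\le2E\Phi'-z\qquad\text{where }J\le c_* .
\end{equation}
On the other hand $z\ge\Phi-P$, and $P$ is nonincreasing. So for each $c>0$,
\begin{equation}\label{large}
J+\Phi+|P|\le C_c(1+|z|)\qquad\text{where }J\ge c .
\end{equation}
Integrating $(h/J)'=-P/J^2$, we find for every $J_0\ge1$ that
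\begin{equation}\label{hlarge}
h\le C_{c,J_0}(1+J)+J|P|/J_0\qquad\text{where }J\ge c .
\end{equation}

\begin{pro}\label{compact}
Every sequence in $\K(M)$ has a subsequence which converges to some $g\in\A$ uniformly and in $W^{1,p}$, and along which $W$, $K$ and $S$ converge in $L^1$ to their values at $Dg$.
\end{pro}

\begin{proof}
The energy bound keeps the gradients in a compact subset of $GL^+(2)$ outside sets of small measure. By Lemma~\ref{limit}(a) and Rellich's theorem, a subsequence of the gradients converges in measure. In view of (F1), \eqref{stress} and Vitali's theorem, it remains to prove that the functions $W(Dg)$, $g\in\K(M)$, are equi-integrable. In the incompressible case this follows from Lemma~\ref{limit}(d).

Consider the compressible case, and allow constants to depend on $M$. By \eqref{z}, \eqref{large} and \eqref{hlarge}, the functions $W1_{\{J\ge c\}}$ are equi-integrable for each $c>0$. Put
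\[w_g(c)=\int_{\{J\le c\}}W(Dg),\qquad w_*=\lim_{c\to0}\ \sup_{g\in\K(M)}w_g(c).\]
We must show that $w_*=0$. Note that $|\{J\le c\}|\le C/h(c)$ for $c\le c_*$, so $\int_{\{J\le c\}}|z|\to0$ uniformly as $c\to0$.

\medskip
\emph{Case $s\ge1$.} Let $c<c_0\le c_*$ and $\ell=\int_c^{c_0}(Jh'')^{1/2}dJ$. By \eqref{h}, $\ell\to\infty$ as $c\to0$. Let $\xi$ equal $1$ on $(0,c]$ and $0$ on $[c_0,\infty)$, with $\xi'=-(Jh'')^{1/2}/\ell$ in between. For the smooth approximations of $g$, \eqref{lin} gives
\[\int|\nabla\xi(J)|\le\frac1\ell\int_{\{c<J<c_0\}}N(h'')^{1/2}|\nabla J|_a\le\frac C\ell\,\D_c^{1/2}.\]
In the limit, the function $u=\xi(\det Dg)$ has $\|u\|_{BV}\le C/h(c_0)+C/\ell$. Apply Lemma~\ref{strip} on $\T$ with $X=\sigma(Dg)$ and $\mu=0$. Together with \eqref{small}, it gives
\[w_g(c)\le\frac C{h(c_0)}+\frac C\ell+\int_{\{J\le c\}}|z| .\]
Letting $c\to0$ and then $c_0\to0$, we obtain $w_*=0$.

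\medskip
\emph{Case $0\le s<1$.} Here we work on the target torus. Let $c<c_0<c_1\le c_*$. Define $\xi$ as before, but with $(h'')^{1/2}$ in place of $(Jh'')^{1/2}$, both in $\xi'$ and in $\ell$. Again $\ell\to\infty$ as $c\to0$. For the smooth approximations $f_j$, put $u_j=\xi(\det Df_j)\circ f_j^{-1}$. By \eqref{lin},
\[\int_{\T'}|\nabla u_j|\,dy=\int|(\cof A)\nabla\xi(J)|\,dx\le\frac C\ell\,\D_c^{1/2},\qquad\int_{\T'}u_j\,dy\le c_0 .\]
A change of variables shows that $u_j$ converges in distributions to $u=\xi(\det Dg)\circ g^{-1}$. Thus $\|u\|_{BV}\le\delta:=c_0+C/\ell$.

Let $X=(\Phi'AA^T/J)\circ g^{-1}$ and $\mu=-h'(J)\circ g^{-1}$. By \eqref{outer}, the divergence of $X-\mu\,\Id$ is $(v/J)\circ g^{-1}$, whose $L^1$ norm is at most $M$. Also $\mu\le|h'(c_1)|$ on the image of $\{J\ge c_1\}$. Lemma~\ref{strip} on $\T'$, written in the variable $x$, therefore gives
\[\int_{\{J\le c\}}(2E\Phi'+2Jh')\le C\int_{\{c<J\le c_1\}}|Jh'|+C(1+|h'(c_1)|)\,\delta .\]
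The integrand on the left equals $z+\Phi+h+Jh'$, which is at least $z+\frac{1-s}2W$. The integral on the right is at most $w_g(c_1)-w_g(c)$. Hence there is $\vartheta<1$, independent of $g$, $c$, $c_0$ and $c_1$, such that
\[w_g(c)\le\vartheta\,w_g(c_1)+C(1+|h'(c_1)|)\,\delta+C\int_{\{J\le c\}}|z| .\]
Take the supremum over $g$, and let $c$, $c_0$, $c_1$ tend to zero in this order. We obtain $w_*\le\vartheta w_*$, so $w_*=0$.
\end{proof}

\subsection{Long-time existence of the gradient flow}

Put $v^n=(f^n-f^{n-1})/\tau$, and let $v_\tau$ be the corresponding step function of $t$. Constant fields $\varphi$ in \eqref{outer} give $\int v^n=0$. By minimality and Proposition~\ref{step},
\begin{equation}\label{discrete}
I(f^n)+\frac\tau2\|v^n\|_2^2\le I(f^{n-1}),\qquad f^n\in\K(\|v^n\|_2).
\end{equation}
Therefore $\int_0^\infty\|v_\tau\|_2^2\le2I(f_0)$ and $\|f_\tau(t)-f_\tau(t')\|_2\le C(|t-t'|+\tau)^{1/2}$. By (F1) and the Arzel\`a--Ascoli theorem, along a subsequence $f_\tau(t)\to f(t)\in\A$ uniformly for every $t$, and $v_\tau\rightharpoonup\partial_tf$ in $L^2$.

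We improve this to strong convergence by an argument of the type used in \cite{rs}. Let
\[\Delta_\tau(t)=\|Df_\tau(t)-Df(t)\|_p^p+\sum_{Q\in\{W,K,S\}}\|Q(Df_\tau(t))-Q(Df(t))\|_1 .\]
These functions are uniformly bounded. By Proposition~\ref{compact}, $\Delta_\tau(t)1_{\{\|v_\tau(t)\|_2\le M\}}\to0$ for every $t$ and $M$. The times with $\|v_\tau(t)\|_2>M$ have measure at most $2I(f_0)/M^2$. Hence $\Delta_\tau\to0$ in $L^1_{loc}[0,\infty)$.

We may now pass to the limit in \eqref{outer} and \eqref{inner}, integrated against a test function of $t$. Using a countable dense set of fields, we conclude that $f$ is a weak solution.

To prove \eqref{ei}, we use De Giorgi's interpolation. For $t=(n-1)\tau+\tau'$ with $0<\tau'\le\tau$, let $\tilde f_\tau(t)$ solve \eqref{scheme} with $\tau'$ in place of $\tau$, and put $\tilde v_\tau(t)=(\tilde f_\tau(t)-f^{n-1})/\tau'$. By \cite[Theorem 3.1.4]{ags},
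\begin{equation}\label{dg}
I(f^n)+\frac12\int_{(n-1)\tau}^{n\tau}\big(\|v_\tau\|_2^2+\|\tilde v_\tau\|_2^2\big)=I(f^{n-1}).
\end{equation}
We have $\tilde f_\tau(t)\to f(t)$ in $L^2$, and $\tilde f_\tau(t)\in\K(\|\tilde v_\tau(t)\|_2)$. By Proposition~\ref{compact}, for almost every $t$ the map $f(t)$ balances some $\tilde v$ with $\|\tilde v\|_2\le\liminf\|\tilde v_\tau(t)\|_2$.

By \eqref{outer}, $\tilde v-\partial_tf(t)$ is orthogonal to all admissible fields $\varphi(f(t))$. The vector $\partial_tf(t)$ lies in the $L^2$ closure of these fields. In the compressible case they are dense, by (F3). In the incompressible case $\partial_tf\circ f^{-1}$ is divergence-free, because $\int\phi(f(t))\,dx$ is constant in $t$ for each smooth function $\phi$ on $\T'$. Thus $\|\partial_tf(t)\|_2\le\|\tilde v\|_2$.

Along a further subsequence, $I(f_\tau(t_0))\to I(f(t_0))$ for $t_0=0$ and almost every $t_0>0$. Summing \eqref{dg} and using Fatou's lemma and lower semicontinuity, we obtain \eqref{ei}. This proves 1).

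For 2), let $m(t)=\liminf\|v_\tau(t)\|_2$, so that $\int_0^\infty m^2\le2I(f_0)$. When $m(t)<\infty$, Proposition~\ref{compact} and a diagonal argument show that Lemma~\ref{limit} applies to $f(t)$ with $B^2=C_0m(t)^2$. Together with \eqref{Glow}, this gives \eqref{second}.

In the compressible case, for almost every $t$ we have $\nabla z=\dv\sigma+A^T\partial_tf\in L^1$, as in \eqref{z}. Both $\nabla z$ and $\dv\sigma$ agree almost everywhere with their approximate counterparts. So the approximate divergence of $S(Df)$ is $A^T\partial_tf$. By the chain rule and the symmetry of $D^2f$, it also equals $A^T\dv DW(Df)$. Since $A$ is invertible, \eqref{gf} follows.

In the incompressible case, Lemma~\ref{limit}(d) shows that
\[A^T\big(\partial_tf-\dv(\Phi'A)\big)=A^T\partial_tf-\dv(\Phi'A^TA-\Phi\,\Id)\]
belongs to $L^q$ for all $q<2$. By \eqref{inner} it annihilates divergence-free fields, so it equals $\nabla\pi$ with $\pi\in W^{1,q}$. Multiplying by $A^{-T}=\cof A$ gives \eqref{gfi}.

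\subsection{Convergence to a homogeneous deformation}

For $g\in\A$ we have $\int Dg=L$ and $\int J=\det L$. Jensen's inequality and \eqref{convex} give
\begin{equation}\label{excess}
\|Dg-L\|_2^2+\|Dg-L\|_p^p\le C\big(I(g)-W(L)\big).
\end{equation}

\begin{pro}\label{loj}
There is a constant $C$, independent of $M$, such that $I(g)-W(L)\le CM^2$ for all $g\in\K(M)$.
\end{pro}

\begin{proof}
Since $I(g)\le I(f_0)$, it is enough to treat small $M$. Suppose $g_k\in\K(M_k)$ with $M_k\to0$. By Proposition~\ref{compact} and Lemma~\ref{limit}(a), a subsequence converges in $W^{1,p}$ to a map of $\A$ for which every $\eta(Dg)$ is constant. Its gradient is therefore $L$. Hence $Dg$ is uniformly close to $L$ in measure when $g\in\K(M)$ and $M$ is small.

Choose $\eta,\eta_1\in C_c^\infty(GL^+(2))$ with values in $[0,1]$, such that $\eta_1=1$ near $L$ and $\eta=1$ on the support of $\eta_1$. Put $u=1-\eta(Dg)$. The function $1-\eta_1(Dg)$ vanishes on at least half of $\T$, so the Sobolev--Poincar\'e inequality gives
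\[|\{u>0\}|\le\int(1-\eta_1(Dg))^4\le CM^4 .\]
By the Cauchy--Schwarz inequality, $\|u\|_{BV}\le CM^2$. Lemma~\ref{strip} with $X=\sigma(Dg)$ and $\mu=0$ then yields $\int_{\{u=1\}}E\Phi'\le CM^2$.

In the incompressible case $W\le E\Phi'$. In the compressible case \eqref{small}--\eqref{hlarge} give $W\le2E\Phi'+C(1+z^2)$, and $\int_{\{u=1\}}(1+z^2)\le CM^2$ by \eqref{z}. In both cases $W$ is bounded on $\{u<1\}$. Therefore
\begin{equation}\label{bad}
\int_{\{u>0\}}(1+W)\le CM^2 .
\end{equation}

The function $\eta(Dg)(Dg-L)$ has mean $-\int u\,(Dg-L)$, which is $O(M^2)$ by \eqref{bad}. Its gradient has $L^2$ norm at most $CM$. By Poincar\'e's inequality,
\begin{equation}\label{good}
\int_{\{u=0\}}|Dg-L|^2\le CM^2 .
\end{equation}
Finally,
\[I(g)-W(L)=\int W(Dg)-W(L)-DW(L):(Dg-L),\]
where $h$ is omitted from $W$ in the incompressible case. The integrand is at most $C|Dg-L|^2$ where $u=0$, and at most $C(1+W)$ elsewhere. The result follows from \eqref{bad} and \eqref{good}.
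\end{proof}

Put $e_n=I(f^n)-W(L)$. By \eqref{discrete} and Proposition~\ref{loj}, $(1+\gamma\tau)e_n\le e_{n-1}$ for some $\gamma>0$ independent of $\tau$. By lower semicontinuity,
\[I(f(t))-W(L)\le e^{-\gamma t}\big(I(f_0)-W(L)\big).\]
The mean of $f(t)$ is constant, so \eqref{excess} gives 3). This completes the proof of Theorem~\ref{main}.

\begin{proof}[Proof of Corollary~\ref{darcy}]
Take $\Phi(E)=E$ in the incompressible case, and put $F=Df\circ f^{-1}$ and $u=\partial_tf\circ f^{-1}$. We have seen that $\dv u=0$, and the first equation is \eqref{outer}. For a smooth field $\varphi$ on $\T'$,
\[\frac d{dt}\int\partial_jf\cdot\varphi(f)\,dx=\int\big(\partial_jf^k\,\partial_tf^l-\partial_tf^k\,\partial_jf^l\big)\,\partial_l\varphi^k(f)\,dx .\]
This holds for smooth $f$ by integration by parts, and for our $f$ by mollification in space and time. In the variable $y$ it is the weak form of $\partial_tF^k_j+\partial_l(u^lF_j^k-F_j^lu^k)=0$. The convergence of $F$ follows from 3).
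\end{proof}

\section{Appendix}
\subsection{Proof of Lemma~\ref{alg}}

Write $f=(f^1,f^2)$, and let subscripts on $f$, $E$, $J$ and $\theta$ denote derivatives. Rotate the source and the target so that $A=\mathrm{diag}(\lambda_1,\lambda_2)$ at the given point. Since $\tan\theta=(f^2_1-f^1_2)/(f^1_1+f^2_2)$, at that point $\theta_k=(f^2_{1k}-f^1_{2k})/N$.

The six second derivatives split into two triples,
\[(\alpha,\beta,\gamma)=(f^1_{11},f^2_{12},f^1_{22})\qquad\text{and}\qquad(f^2_{22},f^1_{12},f^2_{11}).\]
Exchanging the indices $1$ and $2$ in both source and target exchanges the triples, and exchanges $a_1$ with $a_2$. The first component of each vector in the lemma involves only the first triple. Each scalar is a sum of two blocks, one for each triple. It therefore suffices to compute first components and first blocks.

We have $\lambda_1=Na_2$, $\lambda_2=Na_1$ and $a_1+a_2=1$. The first components are
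\begin{gather*}
V^1=a_1\alpha+a_2\gamma,\qquad E_1=N(a_2\alpha+a_1\beta),\qquad J_1=N(a_1\alpha+a_2\beta),\\
\omega^1=(\gamma-\beta)/N,\qquad T^1=N(a_2\gamma-a_1\beta),\qquad Y^1=N(a_2-a_1)(a_2\gamma+a_1\beta).
\end{gather*}
The first block of $G$ is
\[G^{(1)}=a_1\alpha^2+\beta^2+a_2\gamma^2 .\]
Since $J=N^2a_1a_2$, we find
\begin{align*}
J\omega^1+a_1J_1&=Na_1(a_1\alpha+a_2\gamma)=\lambda_2V^1,\\
a_1E_1+Y^1+J\omega^1&=Na_2(a_1\alpha+a_2\gamma)=\lambda_1V^1 .
\end{align*}
This proves (a).

Next, $\frac12\dv T=\det D^2f^1+\det D^2f^2$, whose first block is $\alpha\gamma-\beta^2$. The first block of $\Delta f\cdot V$ is
\[(\alpha+\gamma)(a_1\alpha+a_2\gamma)=G^{(1)}+\alpha\gamma-\beta^2 .\]
Thus $\Delta f\cdot V=G+\frac12\dv T$, which is (b) because $\dv\omega=0$.

The first block of $\frac12\dv Y=\frac12\dv T-\omega\cdot\nabla J$ is
\[\alpha\gamma-\beta^2-(\gamma-\beta)(a_1\alpha+a_2\beta)=(\alpha-\beta)(a_2\gamma+a_1\beta).\]
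Since $2E=N^2(a_1^2+a_2^2)$, the first block of $R$ is
\begin{align*}
R^{(1)}&=(a_2\gamma+a_1\beta)\Big[\frac{(a_2-a_1)(a_2\alpha+a_1\beta)}{a_1^2+a_2^2}-(\alpha-\beta)\Big]\\
&=\frac{(a_2\gamma+a_1\beta)(a_2\beta-a_1\alpha)}{a_1^2+a_2^2}.
\end{align*}
Now $a_1+a_2=1$ gives $a_1^2+a_2^2\ge\frac12$. Together with the convexity of the square, this yields
\begin{align*}
|R^{(1)}|&\le(a_2\gamma+a_1\beta)^2+(a_2\beta-a_1\alpha)^2\\
&\le(a_2\gamma^2+a_1\beta^2)+(a_2\beta^2+a_1\alpha^2)=G^{(1)} .
\end{align*}
This proves (c).

In the same way $(V^1)^2\le G^{(1)}$ and $(T^1)^2\le N^2G^{(1)}$. The last inequality in (d) is the Cauchy--Schwarz inequality applied to $\partial_iE=A:\partial_iA$. \qed

\end{document}
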